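# Stable naked singularities and isotropic big bangs in quadratic gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacuum equations of Stelle's quadratic gravity in four dimensions, without symmetry. For all non-tachyonic couplings and zero cosmological constant, we find an open set of smooth asymptotically flat data on $\mathbb R^3$ whose maximal development has incomplete future null infinity. This development extends smoothly across a Cauchy horizon, up to a timelike curvature singularity that is visible from infinity. Thus weak and strong cosmic censorship both fail in this theory. We also parametrise its isotropic big bangs by data on the singularity and prove that they are nonlinearly stable, which confirms a conjecture of Barrow and Hervik.

## 1 Introduction

Quadratic gravity is the theory of a four-dimensional Lorentzian metric $g$ with Lagrangian $\kappa R-2\Lambda+\beta R^2-\alpha|W|^2$, where $W$ is the Weyl tensor. We always assume $\alpha\beta\ne0$. The field equations are
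$$
E[g]:=\Phi G+(g\Box-\nabla^2)\Phi+\tfrac12(\beta R^2+2\Lambda)g-4\alpha B=0,\qquad \Phi=\kappa+2\beta R. \tag{1.1}
$$
Here $G$ is the Einstein tensor and $B$ is the Bach tensor,
$$
B_{ab}=(\nabla^c\nabla^d+\tfrac12R^{cd})W_{acbd}=\tfrac12\Box R_{ab}-\tfrac16(\nabla_a\nabla_b+\tfrac12g_{ab}\Box)R+(\mathrm{Rm}*\mathrm{Ric})_{ab}, \tag{1.2}
$$
which is trace-free, divergence-free and conformally covariant. If $\Lambda=0$ and $\kappa,\alpha,\beta>0$, the theory describes a graviton and two massive fields, with squared masses $M_0^2=\kappa/6\beta$ and $M_2^2=\kappa/2\alpha$. We call such couplings *non-tachyonic*.

When $\kappa=\Lambda=0$, there are the explicit solutions
$$
g_{\rm model}=\Omega^2\eta,\qquad \Box_\eta\Omega=0, \tag{1.3}
$$
where $\eta$ is the Minkowski metric. They are singular where $\Omega$ vanishes. Taking $\Omega$ to be the time coordinate gives the isotropic big bang $-dt^2+2t\,dx^2$, while other free waves vanish on timelike hypersurfaces. We show that both kinds of singularity occur for open sets of solutions of the full equations.

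**Theorem 1.1** (Rough version of Theorem 1.3). *For all couplings and on every closed 3-manifold, (1.1) has solutions with an isotropic big bang. They are parametrised by scattering data on the singularity, amounting to sixteen free functions. Every such singularity is stable under perturbations of the Cauchy data.*

**Theorem 1.2** (Rough version of Theorem 1.4). *For all non-tachyonic couplings, there is a nonempty open set of smooth, complete, asymptotically flat data for (1.1) on $\mathbb R^3$ that form a naked singularity. Their maximal globally hyperbolic developments have incomplete future null infinity and are smoothly extendible.*

### 1.1 Background on singularities in quadratic gravity

Stelle [Ste77, Ste78] showed that the theory is renormalisable and that its massive spin-2 field carries negative energy. Local well-posedness goes back to Noakes [Noa83]; see also [FHK24].

Isotropic singularities were found to be stable within homogeneous classes in [CDDQ93, BH06]. Barrow and Hervik conjectured that they describe a part of the general solution (see [BH06], and the formulation in [BM07]). Barrow and Middleton [BM07] supported this by a mode analysis of linear inhomogeneous perturbations. Theorem 1.1 proves the conjecture.

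Static naked singularities are well known [Ste78, LPPS15], and some have been proposed as end states of collapse [HR17]. It has been unclear whether naked singularities can form from regular data. Homogeneous dust collapse produces a horizon [BDKS24], and it has been suggested that singularities remain hidden, as is expected in general relativity [Smi26]. On the other hand, the instability of small black holes puts censorship in question [HL23], and simulations of the Einstein–Weyl theory $\beta=0$ indicate that it can end in a naked singularity [ES23]. We know of no earlier proof that a naked singularity forms for (1.1), even in spherical symmetry.

### 1.2 Related equations

The censorship conjectures were formulated by Penrose [Pen69, Pen79] for the Einstein equations, about which we prove nothing. In that setting, stable naked singularities occur for spherical dust [Chr84]. Those of the spherical scalar field are unstable in the class of data considered in [Chr99a], and the vacuum examples of [RS23] have limited regularity.

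Isotropic singularities [GW85] are special for the Einstein–Euler equations, where a Riemannian metric alone determines them [AT99]. The stable big bangs of [FRS23] are Kasner-like.

### 1.3 Ideas of the proof

**A regular system.** We write $g=\Omega^2\gamma$ and $\chi=\Omega\Phi$. Then (1.1) becomes a system for $(\gamma,\Omega,\chi)$ that is polynomial in $\Omega$ and $\chi$, and that stays hyperbolic when they vanish. The singularity is the zero set of a smooth unknown, so it is controlled by Cauchy stability. This is the method that Friedrich [Fri86] applied to conformal infinity. Weyl-invariant formulations with two scalars also appear in cosmology [BCST12]. In (1.1), it is the Bach tensor that prevents the principal part from degenerating.

**Visibility.** We prescribe large, explicit data for the regular system at $t=0$, trivial outside the unit ball, and solve backwards. The solution is an incoming shell in which $\Omega$ is positive at early times and later changes sign. Light from the singularity crosses the shell and enters the exactly flat region $r\ge1+|t|$.

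**The exterior.** To make visibility stable, we must solve up to a piece of null infinity. We use the weak null structure of Lindblad–Rodnianski [LR10], and a variant of Hintz's gauge [Hin23] that removes their logarithmic growth. We let the highest energies grow by a fixed power, independent of the number of derivatives. Sharp decay is then recovered by interpolation and transport equations. This way of closing estimates is used in [FRS23] and, for semilinear blow-up, by Kadar and Li [KL26].

### 1.4 Precise statements

In Gaussian coordinates about a spacelike hypersurface $\Sigma$, a metric reads $-d\tau^2+\sigma(\tau)$. We put $\sigma_j=\partial_\tau^j\sigma(0)$ and denote trace-free parts by a ring. A *data set* for (1.1) is a smooth tuple $(\sigma_0,\dots,\sigma_3)$ satisfying the constraints $E(\partial_\tau,\cdot)=0$. Equivalently, it is given by $d=(\sigma_0,\sigma_1,N_0,N_1)$, where $N_0$ and $N_1$ are the values of $\mathrm{Ric}$ and $\nabla_\tau\mathrm{Ric}$ on $\Sigma$.

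Let $\Sigma$ be closed. An *isotropic big bang* is a solution $g=\Omega^2\gamma$ on $(0,\tau_1]\times\Sigma$ with the following properties. The function $\Omega$ and the Lorentzian metric $\gamma$ are smooth on $[0,\tau_1]\times\Sigma$, and the slices are spacelike. Moreover, $\Omega>0$ for $\tau>0$, while $\Omega=0$ and $d\Omega\neq0$ at $\tau=0$.

*Scattering data* are smooth tuples $(\sigma_0,\sigma_1,\mathring\sigma_2,\pi)$, consisting of a Riemannian metric, two trace-free symmetric tensors, and a symmetric tensor with
$$
\operatorname{div}\pi=4\alpha\,\mathfrak b(\sigma_0,\sigma_1,\sigma_2). \tag{1.4}
$$
Here $\mathfrak b_i=B_{\tau i}|_{\tau=0}$ is computed for the metric $-d\tau^2+\sigma_0+\tau\sigma_1+\frac12\tau^2\sigma_2$. The trace of $\sigma_2$ is fixed by requiring this metric to have $R=0$ at $\tau=0$.

**Theorem 1.3.** *Let $\alpha\beta\ne0$, let $\kappa,\Lambda\in\mathbb R$, and let $\Sigma$ be closed.*

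*(a) For all scattering data there is an isotropic big bang, unique near $\tau=0$, with $\Box_\gamma\Omega=0$ and*
$$
\gamma=-d\tau^2+\sigma(\tau),\qquad \Omega=\tau+O(\tau^3),\qquad \pi=\alpha\mathring\sigma_3+2(\Omega\Phi)|_{\tau=0}\,\sigma_0, \tag{1.5}
$$
*where $\sigma(\tau)$ has the prescribed $\sigma_0,\sigma_1,\sigma_2$. Near its singularity, every isotropic big bang can be written in this form.*

*(b) Given an isotropic big bang, all data sets in a $C^\infty$ neighbourhood of its data at $\tau=\tau_1$ have an isotropic big bang as their maximal past development. The scattering data vary continuously. Every causal geodesic is past incomplete, and $R_{ab}R^{ab}\to\infty$ along it.*

**Remark 1.1** (Free functions). If $\sigma_1=0$, then $\mathfrak b=0$ by time reflection, so scattering data exist for every $\sigma_0$. If $\sigma_0$ has no Killing fields, the divergence is surjective [BE69], so (1.4) is solvable for all $\sigma_1,\mathring\sigma_2$. After subtracting (1.4) and diffeomorphisms, there are $6+5+5+6-3-3=16$ free functions, as for the general solution of (1.1). The Weyl tensor $W^a{}_{bcd}$ is smooth at the singularity, but need not vanish there.

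We turn to asymptotically flat data. Fix any $\lambda>0$, and let $\bar Z$ range over the translations and rotations of $\mathbb R^3$, acting on Cartesian components. Set
$$
\|d\|_k=\sum_{|I|\le k}\|\langle r\rangle^{1/4}\bar Z^I\sigma_0\|_{L^2}+\|\langle r\rangle^{5/4}\bar Z^I(\partial\sigma_0,\sigma_1)\|_{L^2}+\|e^{2\lambda r}\bar Z^I(N_0,N_1)\|_{L^2}.
$$
Let $d_m$ be the data at $t=0$ of the Schwarzschild metric
$$
g_m=-\mu\,dt^2+\mu^{-1}dr^2+r^2d\omega^2,\qquad \mu=1-2m/r .
$$
Let $\zeta$ be a radial cutoff that vanishes near the origin and equals $1$ near infinity.

**Theorem 1.4.** *There is a universal integer $n_0$ with the following property. For non-tachyonic couplings, there are a data set $d_*$ on $\mathbb R^3$, equal to $d_0$ outside a ball, and $\epsilon>0$, such that if a data set $d$ satisfies*
$$
|m|+\|d-d_*-\zeta(d_m-d_0)\|_{n_0}<\epsilon \tag{1.6}
$$
*for some $m\in\mathbb R$, then its maximal globally hyperbolic future development $(\mathcal M_0,g)$ has these properties.*

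*(a) Future null infinity is incomplete. More precisely, the outgoing null geodesics normal to any large coordinate sphere are complete. Transport the ingoing null normal parallel along one of them. The null geodesics that it generates have bounded affine length as their initial point tends to infinity.*

*(b) $\mathcal M_0$ is a proper open subset of a smooth connected solution $(\mathcal M_+,g)$ of (1.1), which extends it to the future.*

*(c) $\mathcal M_+$ has a smooth timelike piece of conformal boundary at which $R_{ab}R^{ab}\to\infty$. A causal curve in $\mathcal M_+$ starts on this piece and escapes to infinity along a complete null geodesic.*

Part (a) contradicts weak cosmic censorship in the formulation of Christodoulou [Chr99b]. Part (b) contradicts strong cosmic censorship in every regularity class up to $C^\infty$.

**Remark 1.2** (The data). The set (1.6) contains data of positive mass; see Remark 5.1. The norm allows the usual $O(r^{-2})$ corrections to Schwarzschild. It requires the Ricci tensor, which is a massive field here, to decay exponentially, at an arbitrarily small rate.

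### 1.5 Outlook and overview

The naked singularities form at lengths small compared with $M_0^{-1}$ and $M_2^{-1}$. The theorem therefore concerns (1.1) as a classical field theory, outside the regime where it is a small correction to general relativity. We do not determine the generic singularity, and we do not treat $\alpha\beta=0$.

Section 2 sets up the regular system. Theorem 1.3 is proved in Section 3. Section 4 treats the exterior region, and Theorem 1.4 is proved in Section 5.

## 2 Geometric and analytic setup

In this section, operators and curvatures refer to $\gamma$ unless indicated otherwise.

### 2.1 The conformal field equations

For scalar functions $\Omega,\chi$, define
$$
\mathcal R=\frac{\Omega(\chi-\kappa\Omega)}{2\beta},\qquad U=\beta\mathcal R^2+2\Lambda\Omega^4,
$$
$$
T_{ab}=(G_{ab}+\gamma_{ab}\Box-\nabla_a\nabla_b)(\Omega\chi)+6\nabla_{(a}\Omega\nabla_{b)}\chi-3\gamma_{ab}\nabla\Omega\cdot\nabla\chi+\tfrac12U\gamma_{ab},
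$$
and consider the system
$$
\mathcal E_\chi:=R\Omega-6\Box\Omega-U_\chi=0,\qquad \mathcal E_\Omega:=R\chi-6\Box\chi-U_\Omega=0,\qquad T=4\alpha B. \tag{2.1}
$$

**Lemma 2.1.** *The system (2.1) is invariant under $(\gamma,\Omega,\chi)\mapsto(\theta^2\gamma,\Omega/\theta,\chi/\theta)$ for smooth $\theta>0$. Where $\Omega>0$, it is equivalent to (1.1) for $g=\Omega^2\gamma$, together with $\chi=\Omega\Phi$.*

*Proof.* These are the Euler–Lagrange equations of
$$
\Omega\chi R+6\nabla\Omega\cdot\nabla\chi-U-\alpha|W|^2 .
$$
Up to a divergence, the first two terms equal $\chi(R-6\Box)\Omega$. The function $U$ is homogeneous of degree four. Hence the action is invariant. Taking $\theta=\Omega$ reduces the second claim to the case $\Omega=1$. Then $\mathcal E_\chi=0$ says that $\chi=\Phi$, the last equation is (1.1), and $\mathcal E_\Omega=0$ is its trace. ∎

Direct differentiation gives, for arbitrary fields,
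$$
\operatorname{tr}T=-\tfrac12(\Omega\mathcal E_\Omega+\chi\mathcal E_\chi),\qquad \operatorname{div}T=-\tfrac12(\mathcal E_\Omega\,d\Omega+\mathcal E_\chi\,d\chi). \tag{2.2}
$$
If $\gamma$ and $\Omega$ are smooth, the conformal transformation law gives, as $\Omega\to0$,
$$
\mathrm{Ric}_g=\Omega^{-2}\big(4\,d\Omega\otimes d\Omega-|d\Omega|^2\gamma\big)+O(\Omega^{-1}),\qquad \Omega^8|\mathrm{Ric}_g|_g^2=12|d\Omega|^4+O(\Omega). \tag{2.3}
$$

We fix the conformal gauge by $R=\mathcal R$. Near a spacelike hypersurface, this is achieved by solving the linear equation $6\Box\theta=(R-\mathcal R)\theta$. The Cauchy data of $\theta$ are free, subject to $\theta>0$. In this gauge, (2.1) becomes
$$
R=\mathcal R,\qquad \Box\Omega=0,\qquad 3\Box\chi=\kappa\Omega\mathcal R-4\Lambda\Omega^3,\qquad T=4\alpha B. \tag{2.4}
$$

### 2.2 The constraints

A *conformal data set* consists of the Gaussian jet $(\sigma_0,\dots,\sigma_3)$ of $\gamma$ and Cauchy data $(\Omega_0,\Omega_1,\chi_0,\chi_1)$ for the scalars, such that
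$$
R-\mathcal R=O(\tau^2),\qquad (T-4\alpha B)(\partial_\tau,\cdot)|_{\tau=0}=0. \tag{2.5}
$$
On $\Sigma$ we have $R=\operatorname{tr}\sigma_2+\dots$ and $\partial_\tau R=\operatorname{tr}\sigma_3+\dots$, where the dots involve only lower $\sigma_j$. The first condition therefore just determines these two traces.

Write $k=\sigma_1/2$, let $D$ be the connection of $\sigma_0$, and let a prime denote $\partial_\tau$. On $\Sigma$,
$$
\begin{aligned}
T_{\tau\tau}&=\Omega\chi G_{\tau\tau}+\operatorname{tr}k\,(\Omega\chi)'-\Delta(\Omega\chi)+3\Omega'\chi'+3D\Omega\cdot D\chi-\tfrac12U,\\
T_{\tau i}&=\Omega\chi G_{\tau i}-D_i(\Omega\chi)'+k_i{}^jD_j(\Omega\chi)+3\Omega'D_i\chi+3\chi'D_i\Omega,\\
B_{\tau i}&=-\tfrac14(\operatorname{div}\mathring\sigma_3)_i+\mathfrak b_i(\sigma_0,\sigma_1,\sigma_2).
\end{aligned}\tag{2.6}
$$
To see the last formula, note that $B(\partial_\tau,\cdot)$ does not involve $\sigma_4$, because $\operatorname{div}B=0$. Each term of $B$ contains four derivatives. Counting indices, $\sigma_3$ can therefore enter $B_{\tau\tau}$ only through $\sigma_1*\sigma_3$, and $B_{\tau i}$ only through $D\sigma_3$. The latter terms are found by inserting $\sigma=\delta+\tau^3\sigma_3/6$ in (1.2). To leading order,
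$$
R_{\tau i}=\tfrac14\tau^2(\operatorname{div}\sigma_3-d\operatorname{tr}\sigma_3)_i,\qquad R=\tau\operatorname{tr}\sigma_3,
$$
which gives (2.6).

A data set for (1.1) is a conformal data set with $(\Omega_0,\Omega_1)=(1,0)$. Using the free Cauchy data of $\theta$, we can change these two functions to any $\Omega_0>0$ and $\Omega_1$. The new conformal data are smooth functions of finitely many derivatives of the old ones.

### 2.3 The Cauchy problem

Fix a reference connection $\mathring\Gamma$ and a one-form $H_a(x,\gamma)$, and put
$$
\Upsilon_a=\gamma_{ad}\gamma^{bc}(\Gamma^d_{bc}-\mathring\Gamma^d_{bc})-H_a .
$$
As in [Noa83], we introduce an independent unknown $N$ for the Ricci tensor. The *reduced system* consists of the two scalar wave equations in (2.4) and
$$
R_{ab}-\nabla_{(a}\Upsilon_{b)}=N_{ab},\qquad \tfrac12\Box N-\tfrac16(\nabla^2+\tfrac12\gamma\Box)\mathcal R+\mathrm{Rm}*\mathrm{Ric}=\frac{T}{4\alpha}. \tag{2.7}
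$$
The terms $\mathrm{Rm}*\mathrm{Ric}$ and $T$ are computed with the actual curvature of $\gamma$. With $u=(\gamma,\Omega,\chi)$, the system has the form
$$
\gamma^{cd}\partial_c\partial_du=F_1(x,u,\partial u,N),\qquad \gamma^{cd}\partial_c\partial_dN=F_2(x,u,\partial u,\partial^2u,N,\partial N),
$$
where $F_1,F_2$ are smooth for all values of $\Omega$, $\chi$ and $\kappa$.

Differentiating the first equation once gives a quasilinear wave system for $(u,\partial u,N)$ with scalar principal part. The standard theory (see [Rin09]) thus applies with $(u,N)\in H^{k+1}\times H^k$, $k\ge4$. It gives local existence, uniqueness, persistence of smoothness and finite speed of propagation. It also gives *Cauchy stability*: a smooth solution on a finite slab persists under small changes of the data and coefficients, and depends continuously on them in each of these norms.

**Proposition 2.2.** *A conformal data set, with any initial lapse and shift, determines Cauchy data for the reduced system. In the domain of dependence, the corresponding solution satisfies $\Upsilon=0$, $N=\mathrm{Ric}$ and (2.4). Solutions of (2.4) with the same data are locally diffeomorphic, on either side of $\Sigma$. No sign condition on $\Omega$ or $\chi$ is needed.*

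*Proof.* Any metric can be brought into the gauge $\Upsilon=0$ near $\Sigma$, with prescribed initial lapse and shift, by solving a semilinear wave equation for a diffeomorphism. Do this for a metric with the given jet, and read off the Cauchy data of $u$ and $N=\mathrm{Ric}$. Doing it for two solutions of (2.4) proves uniqueness.

Now let $(u,N)$ solve the reduced system with these data. Put
$$
\varrho=R-\mathcal R,\qquad \vartheta=\operatorname{tr}N-\mathcal R=\varrho-\operatorname{div}\Upsilon,\qquad \Xi=\Box\Upsilon-d\vartheta .
$$
The scalar equations give $\mathcal E_\chi=\varrho\Omega$ and $\mathcal E_\Omega=\varrho\chi$. By (1.2) and (2.7),
$$
B_{ab}-\frac{T_{ab}}{4\alpha}=\tfrac12\Box\nabla_{(a}\Upsilon_{b)}-\tfrac16(\nabla_a\nabla_b+\tfrac12\gamma_{ab}\Box)\varrho. \tag{2.8}
$$
Take the trace and divergence, and use (2.2). This yields
$$
\Box\vartheta=-\frac{\Omega\chi}{2\alpha}\varrho,\qquad \Box\Upsilon=\Xi+d\vartheta,\qquad \Box\Xi=\mathsf L(\Upsilon,\nabla\Upsilon,\nabla^2\Upsilon,\vartheta,\nabla\vartheta),
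$$
with $\mathsf L$ linear. Differentiating the first two equations gives a linear homogeneous wave system for $(\Upsilon,\nabla\Upsilon,\vartheta,\nabla\vartheta,\Xi)$, with at most first derivatives on the right.

It remains to check that its Cauchy data vanish. The first equation of (2.7) and its normal derivative determine the second and third normal derivatives of $\gamma$. So $\gamma$ has the prescribed 3-jet, and $\Upsilon=O(\tau^3)$, $\varrho,\vartheta=O(\tau^2)$. The equation for $\vartheta$ then gives $\vartheta=O(\tau^4)$.

Put $\xi=d\tau$ and $y=\partial_\tau^3\Upsilon|_\Sigma$. On $\Sigma$, the right side of (2.8) equals
$$
-\tfrac12\xi_{(a}y_{b)}-\tfrac16(\xi_a\xi_b-\tfrac12\gamma_{ab})\,\xi\cdot y .
$$
Its contraction with $\xi^b$ is $y_a/4$, which vanishes by (2.5). Hence $\Upsilon=O(\tau^4)$, and all the Cauchy data vanish. ∎

Taking $(\Omega_0,\Omega_1)=(1,0)$ gives $\Omega\equiv1$, and thus the Cauchy theory of (1.1). Maximal globally hyperbolic developments are obtained from local existence and uniqueness as in [CG69].

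## 3 Isotropic singularities: Proof of Theorem 1.3

*Step 1 (Regularity of $\chi$).* Let $\Omega^2\gamma$ be an isotropic big bang. Then
$$
\chi=\Omega\Phi=\kappa\Omega+2\beta\Omega^{-2}(R\Omega-6\Box\Omega),
$$
so $\chi=\Omega^{-j}c$ with $c$ smooth up to the boundary and $j=2$. For $j\in\{1,2\}$,
$$
\Box\chi=j(j+1)|d\Omega|^2c\,\Omega^{-j-2}+O(\Omega^{-j-1}),\qquad R\chi-U_\Omega=O(\Omega^{-j}+\Omega^{1-2j})=O(\Omega^{-j-1}).
$$
Since $\mathcal E_\Omega=0$ and $|d\Omega|^2\ne0$ at the boundary, $c$ vanishes there. We may thus lower $j$ by one. Doing so twice shows that $\chi$ is smooth, and (2.1) holds up to the boundary.

*Step 2 (Scattering data).* Pass to the gauge (2.4) near the boundary. There is a unique choice of the Cauchy data of $\theta$ for which $\Omega_1=1$ and $\operatorname{tr}\sigma_1=0$. In Gaussian coordinates, $\Box\Omega=0$ then gives $\Omega=\tau+O(\tau^3)$.

For $(\Omega_0,\Omega_1)=(0,1)$, formula (2.6) reduces the constraints (2.5) to
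$$
R=0,\qquad \partial_\tau R=\frac{\chi_0}{2\beta},\qquad 3\chi_1=4\alpha B_{\tau\tau},\qquad \operatorname{div}(\alpha\mathring\sigma_3+2\chi_0\sigma_0)=4\alpha\mathfrak b .
$$
The first three equations determine $\operatorname{tr}\sigma_2$, $\operatorname{tr}\sigma_3$ and $\chi_1$ in turn. The last is (1.4). Hence scattering data correspond bijectively to conformal data sets with $\Omega_0=0$, $\Omega_1=1$ and $\operatorname{tr}\sigma_1=0$. Proposition 2.2 and Lemma 2.1 now give (a).

*Step 3 (Stability).* By Steps 1 and 2 and Proposition 2.2, the given big bang extends, after rescaling, to a solution of (2.4) on a slab $[-\delta,\delta]\times\Sigma$. For small $\delta$, $d\Omega$ is timelike and $\partial_\tau\Omega>0$ on this slab.

Cauchy stability for (1.1) carries a small perturbation from $\tau=\tau_1$ to $\tau=\delta$. There we convert it to conformal data, using the background values of $(\Omega_0,\Omega_1)$. Cauchy stability for (2.4) carries it on to $\tau=-\delta$.

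The perturbed $\Omega$ still changes sign, has timelike gradient, and satisfies $\partial_\tau\Omega>0$. Its zero set is therefore a smooth spacelike graph, and $\Omega^2\gamma$ is an isotropic big bang above it. The graph and the jets of the solution along it vary continuously, hence so do the scattering data.

Every past-directed causal geodesic reaches the graph in finite affine length, and $R_{ab}R^{ab}\to\infty$ there by (2.3). No timelike geodesic can therefore enter a $C^2$ extension to the past. Thus the development is maximal. ∎

## 4 The exterior region

From now on the couplings are non-tachyonic. Define
$$
r_*=r+2m\log(r-2m),\qquad q=r_*-t,\qquad s=1+t,\qquad z=r_*/q,
$$
$$
\mathcal D=\{t\ge0,\ q+s^{-1/4}\ge3\}.
$$
For small $m$, we have $q\ge2$, $r\sim r_*\ge s$ and $1\le z\le s$ in $\mathcal D$. Set
$$
L=\partial_t+\partial_{r_*},\qquad \underline L=\partial_t-\partial_{r_*},\qquad \ell=dr-dt .
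$$
We use Cartesian components, with $x=r\omega$. Indices on $\ell$ and on the perturbation $h=g-g_m$ are raised with $\eta$, and $h_{\ell\ell}=h_{ab}\ell^a\ell^b$.

**Proposition 4.1.** *There is a universal integer $n_1$ with the following property. Let $d$ be a data set on $\{r\ge3/2\}$ with $|m|+\|d-d_m\|_{n_1}\le\epsilon$, where $\epsilon$ is sufficiently small. Then $d$ has a development $g=g_m+h$ on $\mathcal D$, with*
$$
|h|+|\partial h|\lesssim\epsilon r^{-1},\qquad |h_{\ell\ell}|\lesssim\epsilon r^{-5/4},\qquad |\Gamma^a_{bc}\ell^c|\lesssim\epsilon r^{-7/4}. \tag{4.1}
$$
*The function $q+s^{-1/4}$ decreases along future-directed causal curves.*

The proof occupies this section. Let $Z$ range over $\partial_t$ and the $\bar Z$. We write $|u|_k=\sum_{|I|\le k}|Z^Iu|$, and $u=O_k(f)$ means $|u|_k\lesssim f$. The fields $\partial_t$, $\partial_{r_*}$ and the rotations define equivalent norms, and they commute with $L$ and $\underline L$. Integrals and $L^2$ norms are taken over the time slices of $\mathcal D$.

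### 4.1 The equations

With $\Gamma_a=g^{bc}\Gamma_{abc}$, we apply Proposition 2.2 in the gauge
$$
\Gamma_a(g)=\Gamma_a(g_m)-r^{-1}h_{00}\,\ell_a , \tag{4.2}
$$
with $\Omega=1$ and the initial lapse and shift of $g_m$. Put $\widetilde\Box=g^{cd}\partial_c\partial_d$ and $N=\mathrm{Ric}$. The identity
$$
R_{ab}=-\tfrac12\widetilde\Box g_{ab}+\nabla_{(a}\Gamma_{b)}+g^{cd}g^{ef}(\partial_eg_{ca}\partial_fg_{db}-\Gamma_{ace}\Gamma_{bdf})
$$
(see [LSKOR06]), applied to $g$ and to $g_m$, gives
$$
\widetilde\Box h_{ab}=-\frac2r\ell_{(a}\partial_{b)}h_{00}+Q_{ab}-2N_{ab}+\mathrm{Err}_{ab}. \tag{4.3}
$$
Here
$$
Q_{ab}=2\partial_eh_{ca}\partial^eh^c{}_b-2\mathsf G_{ace}\mathsf G_b{}^{ce},\qquad \mathsf G_{ace}=\tfrac12(\partial_ch_{ae}+\partial_eh_{ac}-\partial_ah_{ce}).
$$
The term $\mathrm{Err}$ is a sum of expressions
$$
r^{-2}h,\qquad r^{-2}\partial h,\qquad r^{-1}h\,\partial h,\qquad r^{-1}(\partial h)^2,\qquad h(\partial h)^2 .
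$$
Their coefficients are functions of $(x,h)$, bounded together with all their $Z$- and $h$-derivatives.

Equation (1.1) and its trace give, for constants $c_1,c_2$,
$$
\begin{aligned}
(\widetilde\Box-M_0^2)R&=\partial g*\partial R,\\
(\widetilde\Box-M_2^2)N&=c_1\partial^2R+c_2Rg+\partial g*\partial(N,R)+(\partial^2g+\partial g*\partial g)*N.
\end{aligned}\tag{4.4}
$$

**Remark 4.1** (Finite times). For $k\ge10$, consider
$$
\mathcal N=\|r^{1/4}|h|_k\|+\|r^{5/4}|\partial h|_k\|+\|e^{\lambda r_*}|(R,\partial R)|_k\|+\|e^{\lambda r_*}|(N,\partial N)|_{k-1}\|.
$$
The weights have bounded logarithmic derivatives. The usual energy estimate and Sobolev embedding, applied to (4.3) and (4.4), therefore give
$$
\mathcal N(t)\lesssim\mathcal N(t')+\int_{t'}^tC(\mathcal N)\,\mathcal N
$$
in domains of dependence, on bounded time intervals. One may first restrict to $r\le\bar r-2t$, where all norms are finite, and then let $\bar r\to\infty$.

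Thus the solution continues while $\mathcal N$ is bounded and $h$ is small. If $\mathcal N$ is initially $O(\epsilon)$, it remains so on any fixed interval, for small $\epsilon$. The same holds with the weight $e^{2\lambda r}$, and without the last term in (4.2). Initially, time derivatives are computed from the equations, so the norm $\|\cdot\|_{k+5}$ of the data controls $\mathcal N$.

### 4.2 Bootstrap assumptions and energy estimates

We will choose an absolute integer $A\ge7$, and set $n=32A+4$ and $n_1=2n+5$. Put $X=C_*\epsilon$, where $C_*$ is large and $\epsilon$ is small depending on $C_*$. Assume, for $0\le t\le t_1$,
$$
|\partial h|_{n+2}\le Xr^{-1}q^{-5/4},\qquad |N|_{n+2}\le Xe^{-\lambda q}s^{-A-2},\qquad |h_{\ell\ell}|\le Xr^{-5/4}. \tag{4.5}
$$
By Remark 4.1, we may take $t_1\ge1$, and it suffices to improve (4.5) and bound $\mathcal N$ on finite intervals, with $k=2n$. All constants below are independent of $C_*$ and $t_1$.

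Integration from spatial infinity gives $|h|_{n+2}\lesssim Xr^{-1}q^{-1/4}$. Moreover, $g^{-1}(dq,dq)=O(Xs^{-5/4})$ and $g^{-1}(dq,dt)=1+O(X)$. Hence
$$
d(q+s^{-1/4})=dq-\tfrac14s^{-5/4}dt
$$
is timelike, and its dual vector is future-directed. In particular, the lateral boundary of $\mathcal D$ is a spacelike future boundary.

Let $\mathbb T$ be the energy-momentum tensor of a scalar $\phi$ of mass $M$ with respect to $g$. Put $\mathbf e_M=\mathbb T(\partial_t,-\nabla t)\sim|\partial\phi|^2+M^2\phi^2$ and
$$
w=q^{5/4}z^{-A},\qquad \mathcal K[\phi]^2=\int e^{2\lambda q}\,\mathbf e_M .
$$
Energies are integrated against $\sqrt{|g|}\,dx$.

**Lemma 4.2.** *There are absolute constants $c_0,C_0>0$ such that*
$$
\frac{d}{dt}\int w^2\mathbf e_0+c_0A\int\frac{w^2}{r}|\partial\phi|^2\le C_0\int w^2|\partial\phi||\widetilde\Box\phi|, \tag{4.6}
$$
$$
\int r^{-j}w^2q^{-2}\phi^2\le C_0\int r^{-j}w^2|\partial\phi|^2\qquad(j=0,1), \tag{4.7}
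$$
*whenever these integrals are finite. For $M>0$, there are also $c,C>0$ with*
$$
\frac{d}{dt}\mathcal K^2+c\|e^{\lambda q}(\phi,L\phi)\|^2\le \frac{CX}{s}\mathcal K^2+C\mathcal K\,\|e^{\lambda q}(\widetilde\Box-M^2)\phi\|. \tag{4.8}
$$

*Proof.* Use the multipliers $w^2\partial_t$ and $e^{2\lambda q}\partial_t$. The lateral flux has a good sign. The deformation tensor of $\partial_t$ and the difference $\Box_g-\widetilde\Box$ contribute $O(X/r)\mathbf e_M$ times the weight.

For $g_m$ we have $\nabla q=\mu^{-1}L$. Hence for $g$,
$$
\mathbb T(\partial_t,\nabla q)\ge\tfrac14\big((L\phi)^2+M^2\phi^2\big)-CXr^{-1}\mathbf e_M .
$$
This proves (4.8). Next,
$$
d\log w=\Big(\frac{A+5/4}{q}-\frac A{r_*}\Big)dq-\frac A{r_*}dt .
$$
The coefficient of $dq$ is positive and bounded, and the last term supplies the bulk term in (4.6).

Finally, let $b(q)>0$ be nondecreasing. Since $b\le(qb)'$, integration by parts gives $\int_{q_0}^\infty b\phi^2\le4\int_{q_0}^\infty bq^2(\partial_q\phi)^2$. At fixed $t$, the function $b=q^{1/2}z^{-2A}r_*^{2-j}$ is nondecreasing. This gives (4.7). ∎

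Put $\mathcal K_R=\sum_{|I|\le2n}\mathcal K[Z^IR]$ and $\mathcal K_N=\sum_{|I|\le2n-1}\mathcal K[Z^IN]$, with masses $M_0$ and $M_2$ respectively.

**Lemma 4.3.** *If $A$ is a sufficiently large absolute constant, then*
$$
\|w|\partial h|_{2n}\|+s^{-1}\mathcal K_R+s^{-4}\mathcal K_N\lesssim\epsilon. \tag{4.9}
$$

*Proof.* Commute (4.3) with $Z^I$, $|I|\le2n$. The fields $Z$ commute with $\Box_\eta$. In each product, all factors but one are controlled by (4.5) and $|m|\le X$. With $u_I=|\partial Z^Ih|+q^{-1}|Z^Ih|$, we obtain
$$
|\widetilde\Box Z^Ih|\le\frac1r\Big(C_1u_I+C\sum_{|J|<|I|}u_J+CX\sum_{|J|=|I|}u_J\Big)+2|Z^IN|.
$$
The constant $C_1$ is absolute. It comes only from the terms $r^{-1}\partial h$, $r^{-2}\partial h$ and $r^{-2}h$, when all the $Z$ fall on $h$.

By (4.7), we can choose $A$, independently of the order, so that half of the bulk term in (4.6) absorbs the contribution of $C_1u_I$. Set
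$$
\mathcal H^2=\sum_{|I|\le2n}\delta^{|I|}\int w^2\mathbf e_0[Z^Ih].
$$
For small $\delta$, and then small $X$, the other terms containing $u_J$ are absorbed as well. Since $|N|_{2n}\lesssim r|(N,\partial N)|_{2n-1}$ and $rw\lesssim e^{\lambda q}s^{1-A}$, we find
$$
\mathcal H'\le Cs^{1-A}\mathcal K_N .
$$

Now commute (4.4). Terms with at most $n$ of the $Z$ on the metric coefficients are bounded by $CX/s$ times the energies, apart from the linear source $c_1\partial^2R+c_2R\eta$. In the remaining terms, the massive field is controlled by (4.5). Their weighted norm is at most
$$
CXs^{-A-2}\big\||h|_{2n}+|\partial h|_{2n}\big\|\le CXs^{-2}\mathcal H,
$$
by (4.7) and $w/q\ge s^{-A}$. Thus (4.8) gives
$$
\mathcal K_R'\le CXs^{-1}\mathcal K_R+CXs^{-2}\mathcal H,\qquad \mathcal K_N'\le CXs^{-1}\mathcal K_N+C\mathcal K_R+CXs^{-2}\mathcal H .
$$
For $CX\le1$ and $A\ge7$, the sum $\mathcal S=\mathcal H+s^{-1}\mathcal K_R+s^{-4}\mathcal K_N$ satisfies $\mathcal S'\le Cs^{-2}\mathcal S$. Grönwall's inequality finishes the proof. ∎

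### 4.3 Interpolation and decay of the massive fields

Sobolev embedding on $[r,r+1]\times S^2$ and (4.9) give
$$
|\partial h|_{2n-2}\lesssim\epsilon r^{-1}q^{-5/4}z^A .
$$
In the coordinates $(t,q+s^{-1/4},\omega)$, the bootstrap region is a product, and the weights are comparable on unit boxes. On these boxes we interpolate between the last bound and (4.5). The interpolation exponent at order $n+6$ is $4/(n-4)=1/(8A)$. After also integrating in $r$, we get
$$
\partial h=O_{n+6}(\varpi z^{1/8}),\qquad h=O_{n+6}(q\varpi z^{1/8}), \tag{4.10}
$$
where
$$
\varpi=Yr^{-1}q^{-5/4},\qquad Y=C_*^{-1/(8A)}X\in[\epsilon,X].
$$

**Lemma 4.4.** $|N|_{n+3}\lesssim\epsilon e^{-\lambda q}s^{-A-2}$.

*Proof.* Let $k_R^2$ and $k_N^2$ be the sums of $\mathcal K[\phi]^2$ over $\phi=Z^IR$ with $|I|\le n+6$, and over $\phi=Z^IN$ with $|I|\le n+5$. Put $j=n-5$. For each such $\phi$, spatial interpolation and (4.9) give
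$$
\|e^{\lambda q}\partial_x\phi\|\lesssim s^{1/4}\|e^{\lambda q}\phi\|+s^{(1-j)/4}\|e^{\lambda q}\partial_x^{\le j}\phi\|\lesssim s^{1/4}\|e^{\lambda q}\phi\|+\epsilon s^{4+(1-j)/4}.
$$
Since $\partial_t=L-\partial_{r_*}$, the bulk term in (4.8) is at least $cs^{-1/2}\mathcal K[\phi]^2-C\epsilon^2s^{8-j/2}$.

At these orders, (4.10) shows that the variable coefficients in the commuted equations (4.4) are $O(Xs^{-7/8})$. They are absorbed by this bulk term. Hence
$$
(k_R^2)'+cs^{-1/2}k_R^2\lesssim\epsilon^2s^{8-j/2},\qquad (k_N^2)'+cs^{-1/2}k_N^2\lesssim\epsilon^2s^{8-j/2}+s^{1/2}k_R^2 .
$$
Each integration costs a factor $s^{1/2}$. Therefore $k_N\lesssim\epsilon s^{5-j/4}\le\epsilon s^{-A-2}$, and Sobolev embedding gives the claim. ∎

### 4.4 Transport estimates

*Step 1 (Tangential derivatives).* The radial form of the Schwarzschild wave operator and (4.10) give
$$
r\,g_m^{cd}\partial_c\partial_dh=-\mu^{-1}L\underline L(rh)+O_{n+4}(\varpi z^{-7/8}), \tag{4.11}
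$$
because the remainder consists of terms $r^{-1}Z^{\le2}h$. Lemma 4.4 gives $rN=O_{n+3}(\varpi z^{-1})$. Inserting (4.10) in (4.3), we find
$$
\underline LL(rh)=O_{n+3}(\varpi z^{1/4}).
$$
Integrate along $\underline L$ from $t=0$. Going backwards along such a ray, $q$ increases at rate two, $z$ decreases, and $r_*$ at most doubles. Hence
$$
L(rh)=O_{n+3}(q\varpi z^{1/4})=O_{n+3}(r\varpi z^{-3/4}). \tag{4.12}
$$
Angular derivatives are bounded by $r^{-1}|Zh|$. With $\dot h=-\partial_th$, it follows that
$$
\partial_ch=\ell_c\dot h+O_{n+3}(\varpi z^{-3/4}). \tag{4.13}
$$

*Step 2 (The gauge condition).* Substituting (4.13) in (4.2) gives
$$
\dot h_{ab}\ell^b=\tfrac12\ell_a\operatorname{tr}\dot h+O_{n+3}(\varpi z^{-3/4}). \tag{4.14}
$$
Contracting with $\ell^a$ yields $\partial_rh_{\ell\ell}=O_{n+3}(Yr^{-7/4}q^{-1/2})$. Integration from infinity then gives
$$
h_{\ell\ell}=O_{n+3}(Yr^{-5/4}). \tag{4.15}
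$$

Differentiating (4.13), we have $\partial_c\partial_dh=\ell_c\ell_d\partial_t^2h+O_{n+2}(\varpi z^{-3/4})$. Together with (4.15) and $z\lesssim r$, this shows that
$$
r(g^{cd}-g_m^{cd})\partial_c\partial_dh=O_{n+2}(\varpi z^{-1/8}).
$$
Inserting (4.13) and (4.14) in $Q$, and using that $\ell$ is null, we also get
$$
rQ_{ab}=r\,\mathfrak q\,\ell_a\ell_b+O_{n+2}(\varpi z^{-5/8}),\qquad \mathfrak q=\tfrac14(\operatorname{tr}\dot h)^2-\tfrac12\dot h_{cd}\dot h^{cd}.
$$

*Step 3 (The transversal derivative).* Let $P=\underline L(rh)=-2r\dot h-L(rh)$. By (4.11), (4.12) and Step 2, equation (4.3) becomes
$$
LP_{ab}=-\mu\,\ell_a\ell_b\big(r^{-1}P_{00}+r\mathfrak q\big)+O_{n+2}(\varpi z^{-1/8}).
$$
We have $Lr=\mu$, $L\ell_a=0$ and $\ell_0^2=1$. Estimating $\mathfrak q$ by (4.5), we obtain
$$
L(rP_{00})=O_{n+2}\big((Y+X^2)q^{-5/4}\big),\qquad L(P_{ab}-\ell_a\ell_bP_{00})=O_{n+2}(\varpi z^{-1/8}).
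$$
Along $L$, the function $q$ is constant, and $\int_q^\infty r_*^{-1}z^{-1/8}\,dr_*=8$. Integration from $t=0$ therefore gives $P=O_{n+2}((Y+X^2)q^{-5/4})$. By (4.12) and (4.13),
$$
|\partial h|_{n+2}\lesssim(Y+X^2)\,r^{-1}q^{-5/4}.
$$

*Step 4 (Conclusion).* For large $C_*$ and then small $\epsilon$, the last bound, Lemma 4.4 and (4.15) improve all of (4.5). By (4.9) and Remark 4.1, the solution exists on all of $\mathcal D$. Finally, (4.13) and (4.14) give $\mathsf G_{ace}\ell^e=O(\varpi z^{-3/4})=O(\epsilon r^{-7/4})$, which proves the last bound in (4.1). ∎

### 4.5 Outgoing null geodesics

**Lemma 4.5.** *In Proposition 4.1, consider a null geodesic starting at $t=0$, $r_*\ge4$, with tangent $V^a=\ell^a+O(\epsilon/r)$. It is future complete and $r\to\infty$ along it. Moreover, $q$ changes by $O(\epsilon)$, $V=\ell+O(\epsilon)$, and parallel transport differs from the identity matrix by $O(\epsilon)$.*

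*Proof.* Assume, as a bootstrap, that $q\ge3$ and $|V-\ell|\le1/4$. Then $r$ grows at a rate comparable to one. Let $\jmath=|x\times\vec V|$. Since $V$ is null, $|V-V^0\ell|\lesssim(\jmath+\epsilon)/r$. By (4.1),
$$
|\Gamma^a_{bc}V^c|\lesssim\epsilon r^{-7/4}+\epsilon(\jmath+\epsilon)r^{-2}.
$$
We have $|\dot\jmath|\le r|\dot V|$, so Grönwall's inequality gives $\jmath\lesssim\epsilon r^{1/4}$. Thus $|\Gamma V|\lesssim\epsilon r^{-7/4}$ is integrable, which controls $V$ and parallel transport. Finally, the null condition reads
$$
\mu\,\dot q\,(\dot r_*+\dot t)=-\jmath^2r^{-2}-h(V,V)=O(\epsilon r^{-5/4}).
$$
So $q$ changes by $O(\epsilon)$, and the bootstrap closes. ∎

## 5 Naked singularities: Proof of Theorem 1.4

If $g$ solves (1.1) with $\Lambda=0$, then $c^2g$ solves it with $\kappa$ replaced by $\kappa/c^2$. Since $\lambda$ is arbitrary, it suffices to prove the theorem for one small $\kappa>0$, given $\alpha,\beta>0$. We take $n_0=n_1+20$.

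*Step 1 (The model).* Choose an even function $F\in C_c^\infty((-1,1))$, not identically zero, that vanishes near $0$ and has integral zero. Set
$$
\bar\Omega=1+\frac{F(t+r)-F(t-r)}{r},\qquad f=\frac2r\int_0^rF .
$$
Then $f$ is supported in $0<r<1$, and $\bar\Omega$ is the free wave with data $(1,\Delta f)$ at $t=0$.

Write $\min F=F(v_0)=-r_0$, with $v_0\in(-1,0)$. Multiplying $F$ by a large constant and using Sard's theorem, we arrange that $r_0\ge10$ and that $0$ is a regular value of $\bar\Omega$. Put $t_0=-r_0-3$.

On the slab $[t_0,0]\times\mathbb R^3$, the pair $(\gamma,\Omega)=(\eta,\bar\Omega)$ has three properties.

1. The set $\mathcal Z=\{\Omega\le0\}$ is compact and lies in $t_0<t<0$, and $0$ is a regular value of $\Omega$.
2. $\{t=0,\ r\le10\}\subset I^+(\mathcal Z)$.
3. A timelike curve starts at a zero of $\Omega$ where $d\Omega$ is spacelike, runs through $\{\Omega>0\}$, and ends in $\{t=0,\ r\ge10\}$.

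For the first, note that at $t=t_0$ the function $\bar\Omega-1$ is supported in $r\ge r_0+2$, so $\bar\Omega>0$ there.

For the others, consider the sphere $S=\{r=r_0,\ t=v_0-r_0\}$. On $S$ we have $\bar\Omega=0$ and $d\bar\Omega=dr/r_0$. Uniformly timelike radial segments join $S$ to all points of $\{t=0,\ r\le10\}$. The same is true for a nearby sphere on which $\bar\Omega<0$. The outgoing radial line of speed $1/2$ from $S$ leaves $\mathcal Z$ transversally. Afterwards it has $r>r_0$, so $\bar\Omega\ge1-r_0/r>0$ on it.

These arguments also show that the three properties persist under uniformly $C^1$-small perturbations of $(\gamma,\Omega)$.

*Step 2 (An exact solution).* At $t=0$, prescribe
$$
\sigma_0=\delta,\qquad \sigma_1=\sigma_2=0,\qquad (\Omega_0,\Omega_1)=(1,\Delta f),\qquad(\chi_0,\chi_1)=(\kappa,0),
$$
$$
\sigma_3=\frac{3\kappa}{2\alpha}\Big(D^2f-\tfrac13\Delta f\,\delta\Big)-\frac{\kappa}{6\beta}\Delta f\,\delta . \tag{5.1}
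$$
We check the constraints (2.5). First, $R=\mathcal R=0$ and $\partial_\tau R=-\kappa\Delta f/2\beta=\partial_\tau\mathcal R$. Next, by (2.6) and the discussion after it,
$$
T_{\tau\tau}=B_{\tau\tau}=0,\qquad T_{\tau i}=-\kappa\,\partial_i\Delta f=4\alpha B_{\tau i}.
$$

Solve the reduced system backwards, in wave coordinates. For $\kappa=0$, the solution is $(\gamma,\Omega,\chi,N)=(\eta,\bar\Omega,0,0)$. By Cauchy stability, for small $\kappa>0$ there is a smooth solution $(\gamma_*,\Omega_*,\chi_*)$ of (2.4) on the slab, as close to this one as we wish. By finite speed of propagation, it equals $(\eta,1,\kappa)$ for $r\ge1+|t|$.

Fix such a $\kappa$. Let $d_*$ be the data of $\Omega_*^2\gamma_*$ on $\Sigma=\{t=t_0\}$. They are smooth and complete, and they are flat outside a ball.

*Step 3 (Perturbation).* Let $d$ satisfy (1.6). Different cutoffs $\zeta$ give equivalent conditions, so assume that $\zeta$ is supported in $r>1+|t_0|$. Convert $d$ to conformal data using the Cauchy data of $\Omega_*$, and impose the gauge $\Gamma_a(\gamma)=\zeta\Gamma_a(g_m)$.

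The background, with $\gamma_*$ replaced by $\gamma_*+\zeta(g_m-\eta)$, solves the reduced system up to a compactly supported error of size $O(|m|)$. We use its initial lapse and shift. Cauchy stability gives a solution $(\gamma,\Omega,\chi)$ on the slab that is $O(\epsilon)$-close to it. In particular, properties 1–3 hold.

For large $r$ we have $\Omega=1$, and Remark 4.1 propagates the weighted norms. Hence the data of $g=\Omega^2\gamma$ on $\{t=0,\ r\ge3/2\}$ are $O(\epsilon)$-close to $d_m$ in $\|\cdot\|_{n_1}$. Proposition 4.1 continues $g$ to $\mathcal D$. By local existence and geometric uniqueness, the slab and $\mathcal D$ join smoothly along $t=0$.

Call their union $\mathcal M$, and extend $\Omega$ as a positive function on $\mathcal D$. Then $\mathcal M$ carries a smooth conformal structure, every past-directed causal curve reaches $\Sigma$, and causal pasts of points are compact. Its future boundary is
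$$
\partial^+\mathcal M=\{t=0,\ r_*\le2\}\cup\{t\ge0,\ q+s^{-1/4}=3\},
$$
where the first set denotes the ball bounded by the sphere $r_*=2$.

By (4.1), the radial curves in $\mathcal D$ on which $q-s^{-1/4}$ is constant are timelike: their tangents have squared length at most $(C\epsilon-c)s^{-5/4}$. Following them back to $t=0$ and using property 2, we find
$$
\partial^+\mathcal M\cup(\mathcal D\cap\{q\le8\})\subset I^+(\mathcal Z). \tag{5.2}
$$
Therefore
$$
\mathcal M_0:=\mathcal M\setminus J^+(\mathcal Z)
$$
is a globally hyperbolic future development of $d$. Since $\mathcal Z$ is compact and $q+s^{-1/4}$ decreases along causal curves, $\mathcal M_0$ contains all points of $\mathcal D$ with sufficiently large $q$.

*Step 4 (Maximality).* Suppose that $\mathcal M_0$ is properly contained in a globally hyperbolic future development $\mathcal M'$. Then some timelike curve $c$ in $\mathcal M_0$ has a future endpoint $p'\in\mathcal M'\setminus\mathcal M_0$. Its past $I^-(c)$ lies in the compact set $J^-(p')\subset\mathcal M'$.

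If $t\to\infty$ along $c$, then $I^-(c)\cap\Sigma$ would be unbounded. So $c$ also has an endpoint $p\in\mathcal M$, and necessarily $p\in J^+(\mathcal Z)$.

Choose a point $x$ at which $t$ is minimal on $\mathcal Z\cap J^-(p)$. Then $\Omega(x)=0$. The set $J^-(x)\setminus\{x\}$ lies in $\mathcal M_0$ and in the closure of $I^-(c)$, hence in $J^-(p')$.

Since $d\Omega(x)\ne0$, some null geodesic arrives at $x$ with $\gamma$-affine tangent $V$ satisfying $V\Omega\ne0$. Its $g$-affine tangent is $\Omega^{-2}V$, and (2.3) gives
$$
\mathrm{Ric}_g(\Omega^{-2}V,\Omega^{-2}V)\sim4\Omega^{-6}(V\Omega)^2\to\infty .
$$
But this geodesic stays in a compact subset of the globally hyperbolic spacetime $\mathcal M'$. It therefore has an endpoint there and extends as a geodesic, which is a contradiction. So $\mathcal M_0$ is the maximal future development.

*Step 5 (Conclusion).* An outgoing null geodesic normal to a large sphere in $\Sigma$ reaches $t=0$ with tangent $\ell+O(\epsilon/r)$. By Lemma 4.5, it is complete, remains in $\mathcal M_0$, and satisfies $q\le q_1$ for some $q_1$.

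The transported ingoing normal is $\partial_t-\partial_r+O(\epsilon)$. The Christoffel symbols tend to zero as $r\to\infty$. Hence, for initial points far enough out, the ingoing geodesics have $\dot q\le-1$ until they reach $q=8$. By (5.2), they leave $\mathcal M_0$ within affine length $q_1$. This proves (a).

Let $\mathcal M_+$ be the component of $\{\Omega>0\}\setminus\partial^+\mathcal M$ that contains $\mathcal M_0$. By Lemma 2.1, it is a smooth solution of (1.1). It contains the interior of $\mathcal D$, so by (5.2) it is strictly larger than $\mathcal M_0$. This proves (b).

Finally, near the initial point of the curve in property 3, the hypersurface $\{\Omega=0\}$ is timelike. By (2.3), $R_{ab}R^{ab}\to\infty$ there. Continuing the curve from $t=0$ by a geodesic of Lemma 4.5 proves (c). ∎

**Remark 5.1** (Positive mass). Every small $m$, of either sign, occurs in (1.6). To see this, choose a closed spherical shell on which $\Delta f\ne0$. In (5.1), replace $(\sigma_0,\sigma_2)$ by a spherically symmetric pair with $R=0$ that interpolates across the shell between flat data and those of $g_m$.

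The normal constraint is then $3\Omega_1\chi_1=4\alpha B_{\tau\tau}-\kappa G_{\tau\tau}$. It is solved by some $\chi_1=O(m)$ supported in the shell. The tangential constraint is the radial ODE
$$
\alpha\operatorname{div}\mathring\sigma_3=d(\kappa\Omega_1+\chi_1).
$$
It has a compactly supported solution if $\kappa\Omega_1+\chi_1$ is orthogonal to the divergence of the radial conformal Killing field. An $O(m)$ change of $\Omega_1$ away from the shell achieves this. The remaining constraint fixes $\operatorname{tr}\sigma_3$. Solving back to $t=t_0$ in the gauge of Step 3 gives the required data.
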